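# On guessing at double successors, and a problem of Erdős and Hajnal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two results about colourings of pairs at double successor cardinals. The first is a theorem of ZFC: if $\lambda=\theta^+$, then $\lambda^+\not\to(\lambda^2+\theta)^2_2$. In particular $\omega_2\not\to(\omega_1^2+\omega)^2_2$. This answers in the negative the question of Erdős and Hajnal whether $\omega_2\to(\alpha)^2_2$ can hold for all $\alpha<\omega_2$. The colouring comes from a weak version of $\clubsuit$ on $\lambda^+$, which follows from $2^\theta=\theta^+$ whatever the value of $2^\lambda$. The second result shows that the bound is exact at $\omega_2$: it is consistent, relative to an almost huge cardinal, that $\omega_2\to(\alpha)^2_2$ for every $\alpha<\omega_1^2+\omega$.

## 1. Introduction and background

A guessing principle which is independent of ZFC at $\aleph_1$ may have a weak form which is provable higher up. Džamonja and Shelah [DjSh] found such a form of $\clubsuit$. For regular $\lambda\ge\aleph_3$ they construct clubs $E_\delta\subseteq\delta$, with order types bounded below $\lambda^+$, such that every unbounded subset of $\lambda^+$ consisting of ordinals of cofinality $\lambda$ meets $E_\delta$ cofinally for stationarily many $\delta$. Their construction repeatedly fills the gaps of a club with further clubs, which amounts to using the walks of Todorčević [To2]. For recent ZFC constructions at $\aleph_2$ in a similar spirit, see [InRi] and [Dow].

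We use the same walks to guess on *bounded* sets. There are $2^\lambda$ of these, and we want each of them to be guessed by almost every ordinal above it. Throughout, $\lambda^2$, $\omega_1^2$ and $\theta\cdot\omega$ refer to ordinal arithmetic.

**Definition 1.1.** Suppose that $\theta$ is an infinite cardinal and $\lambda=\theta^+$. By $\clubsuit^{\rm bd}(\lambda^+)$ we mean that there are functions $h_\delta:\delta\to\theta$, for $\delta<\lambda^+$, with the following property. Whenever $X\subseteq\lambda^+$ has order type $\lambda^2$ and $f:X\to\theta$, we have
$$\sup\{\alpha\in X: h_\delta(\alpha)=f(\alpha)\}=\sup X$$
for all $\delta\in[\sup X,\lambda^+)$ outside a set of order type $<\theta\cdot\omega$.

If $X$ is unbounded in $\lambda^+$, we can apply this to the first $\lambda^2$ elements of each tail of $X$. It follows that any $f:X\to\theta$ agrees with $h_\delta$ cofinally in $\delta$, for club many $\delta$. We shall see that $2^\theta=\theta^+$ implies $\clubsuit^{\rm bd}(\lambda^+)$.

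Our reason for guessing on bounded sets comes from the partition calculus. Recall that $\kappa\to(\alpha,\beta)^2$ says that every $d:[\kappa]^2\to2$ has a $0$-homogeneous set of order type $\alpha$ or a $1$-homogeneous set of order type $\beta$. When $\alpha=\beta$ one writes $\kappa\to(\alpha)^2_2$. Baumgartner and Hajnal [BaHa] proved that $\omega_1\to(\alpha)^2_2$ for all $\alpha<\omega_1$. Todorčević [To1] showed that consistently even $\omega_1\to(\omega_1,\alpha)^2$ for all $\alpha<\omega_1$. A problem of Erdős and Hajnal (see [FoHa], [HaLa]) concerns the next cardinal:

> Is it consistent that $\omega_2\to(\alpha)^2_2$ for every $\alpha<\omega_2$?

Under CH the relation holds for $\alpha=\omega_1+1$ by Erdős and Rado [ErRa], and for all $\alpha<\omega_1+\omega$ by Baumgartner, Hajnal and Todorčević [BHT]. The earlier negative results in the presence of CH use additional hypotheses. Hajnal [Ha] derived $\omega_2\not\to(\omega_2,\omega_1+2)^2$ from GCH. The method of Prikry [Pr] gives the consistency of GCH with $\omega_2\not\to(\omega_1+\omega)^2_2$, and this relation holds in $L$ by Rebholz [Re]. From large cardinals, Laver [La] obtained the positive relation for $\alpha=\omega_1\cdot2+1$. The strongest earlier positive result known to us is the following.

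**Fact 1.2 (Foreman–Hajnal [FoHa]).** Suppose that CH holds and that there is a normal $\aleph_1$-dense ideal on $\omega_1$. Then $\omega_2\to(\omega_1^2+1,\alpha)^2$ for all $\alpha<\omega_2$.

Woodin proved that the hypothesis of Fact 1.2 is consistent relative to an almost huge cardinal, see [Fo].

We show in §2 that the answer to the problem is negative. In ZFC,
$$\omega_2\not\to(\omega_1^2+\omega)^2_2,$$
and a corresponding relation holds at every double successor (Theorem 2.7). So neither the Baumgartner–Hajnal theorem nor Todorčević's relation has a consistent analogue at any double successor. Some restriction on $\lambda$ is needed, since $\lambda^+\to(\lambda^3)^2_2$, and much more, holds for measurable $\lambda$ by [FoHa].

In §3 we show that under the hypothesis of Fact 1.2 we have $\omega_2\to(\omega_1^2+n)^2_2$ for all $n<\omega$. Hence $\omega_1^2+\omega$ cannot be lowered.

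Besides walks, §2 uses the classical diagonalisation under $2^\theta=\theta^+$, as in [EHR]. The way elementary submodels are used in §3 comes from [BHT].

The rest of this section collects the background that we need.

**Notation 1.3.** For sets of ordinals, $A<B$ means that every element of $A$ is below every element of $B$. "For all large $\alpha<\beta$" means "for all $\alpha$ in some nonempty final segment of $\beta$".

**Fact 1.4.**

1. (Sierpiński, Kurepa; see [EHR].) $2^\theta\not\to(\theta^+)^2_2$ for every infinite cardinal $\theta$.
2. (Erdős–Dushnik–Miller [DuMi].) $\omega_2\to(\omega_2,\omega)^2$.

**Observation 1.5.** Suppose that $\lambda$ is regular, and that a set of order type $\lambda^2$ is the union of fewer than $\lambda$ sets. Then one of them has order type $\lambda^2$.

[Why? Cut the set into $\lambda$ consecutive intervals of type $\lambda$. Each interval meets one of the sets in $\lambda$ points, and the same set occurs for $\lambda$ many intervals.]

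**Definition 1.6 (after Todorčević [To2]).** Let $\lambda$ be regular and uncountable. For limit $\delta<\lambda^+$ fix a club $c_\delta$ of $\delta$ of order type ${\rm cf}(\delta)$, and let $c_{\gamma+1}=\{\gamma\}$. For $\alpha\le\delta<\lambda^+$ define a finite set $P(\alpha,\delta)\subseteq\lambda$ by recursion on $\delta$:
$$P(\alpha,\alpha)=\emptyset,\qquad P(\alpha,\delta)=\{{\rm otp}(c_\delta\cap\alpha)\}\cup P(\alpha,\min(c_\delta\setminus\alpha))\quad\text{for }\alpha<\delta.$$
Its elements are the *positions* of the walk from $\delta$ to $\alpha$. For $\alpha<\delta$ let $m(\alpha,\delta)=\max P(\alpha,\delta)$.

**Observation 1.7.** Suppose that $\beta<\lambda^+$ has cofinality $\lambda$.

1. For every $\nu<\lambda$, we have $m(\alpha,\beta)\ge{\rm otp}(c_\beta\cap\alpha)>\nu$ for all large $\alpha<\beta$.
2. If $D\subseteq[\beta,\lambda^+)$ and $|D|<\lambda$, then for all large $\alpha<\beta$,
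$$(\forall\delta\in D)\quad P(\alpha,\delta)=P(\beta,\delta)\cup P(\alpha,\beta).$$

[Why? Item (1) holds because $c_\beta$ has order type $\lambda$. For (2), as $|D|<{\rm cf}(\beta)$, it is enough to treat a single $\delta$, and we use induction on $\delta$. The case $\delta=\beta$ is trivial. If $\delta>\beta$, then $c_\delta\cap\beta$ is a proper initial segment of $c_\delta$. So it has size $<\lambda$ and is bounded in $\beta$. Thus for all large $\alpha<\beta$ we have $c_\delta\cap\alpha=c_\delta\cap\beta$, and so $\min(c_\delta\setminus\alpha)=\min(c_\delta\setminus\beta)$. Apply the induction hypothesis to this ordinal.]

## 2. A version of $\clubsuit$ and a ZFC colouring

**Theorem 2.1.** Suppose that $\theta$ is an infinite cardinal and $\lambda=\theta^+=2^\theta$. Then there are functions $h_\delta:\delta\to\lambda$, for $\delta<\lambda^+$, such that:

(i) If $A<B$ are subsets of $\lambda^+$ with ${\rm otp}(A)=\lambda^2$ and ${\rm otp}(B)=\theta\cdot\omega$, and $\xi<\lambda$, then there is $\alpha\in A$ with
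$$\xi\subseteq\{h_\delta(\alpha):\delta\in B\}.$$

(ii) If $H\subseteq\lambda^+$ has order type $\lambda^2+\theta$, then
$$\{h_\delta(\alpha):\alpha,\delta\in H\ \&\ \alpha<\delta\}=\lambda.$$

**Remark 2.2.** Here is the idea of the proof. A suitable walk from $\delta$ into a set of type $\lambda^2$ passes through a large position $i$, and later through a much larger position $m$. We attach to each $\delta$ a function $g_\delta:\lambda\to\lambda$. The value $g_\delta(i)$ tells the relevant ordinals $\delta$ apart, and $m$ is late enough to diagonalise against the sequence of these values.

The colouring cannot know which position plays the role of $i$, so it uses all positions with $g_\delta(i)<m$. The rapid growth of the functions $g_\delta$ will make the unwanted positions harmless.

**Proof.** We first choose three auxiliary objects.

*A rank.* Let $\mathcal S$ be the set of all sequences $s=\langle s_j:j<\theta\rangle$ of finite subsets of $\lambda\times\lambda$. Since $\lambda^\theta=\lambda$, we can list $\mathcal S$ as $\{s^\zeta:\zeta<\lambda\}$. For $m<\lambda$, consider those $s^\zeta$ with $\zeta<m$ all of whose entries are subsets of $m\times m$. Let $\mathcal S_m$ consist of the coordinatewise unions of finitely many of them.

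The sets $\mathcal S_m$ increase with $m$ and have size $\le\theta$. Each is closed under finite coordinatewise unions, and together they exhaust $\mathcal S$. Let
$${\rm rk}(s)=\min\{m:s\in\mathcal S_m\}.$$
Every ordinal occurring in an entry of $s$ is less than ${\rm rk}(s)$.

*A diagonalisation.* For each $m<\lambda$ choose $w_m:[\lambda\times\lambda]^{<\aleph_0}\to\lambda$ such that

$(\ast)$ if $s\in\mathcal S_m$ is one-to-one, then $m\subseteq\{w_m(s_j):j<\theta\}$.

[Why can we? List the pairs $(s,\xi)$, with $s\in\mathcal S_m$ one-to-one and $\xi<m$, in order type $\le\theta$. At the stage of $(s,\xi)$, fewer than $\theta$ values of $w_m$ have been assigned. So we may assign the value $\xi$ to an unused entry of $s$.]

*Fast functions.* We define $g_\delta:\lambda\to\lambda$ by recursion on $\delta<\lambda^+$. Suppose that $D$ has order type $\theta$, with increasing enumeration $\langle\delta_j:j<\theta\rangle$, and that $g_\delta$ is defined for $\delta\in D$. For $i<\lambda$ put
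$$s^{D,i}=\big\langle\{(i,g_{\delta_j}(i))\}:j<\theta\big\rangle,\qquad G_D(i)={\rm rk}(s^{D,i}).$$
Thus $g_\delta(i)<G_D(i)$ for $\delta\in D$. We require:

$(\ast\ast)$ If $f=g_\gamma$ for some $\gamma<\delta$, or $f=G_D$ for some $D\subseteq\delta$ of order type $\theta$, then $f(i)<g_\delta(i)$ for all large $i<\lambda$.

There are at most $\lambda^\theta=\lambda$ such functions $f$, and $\lambda$ is regular, so $g_\delta$ can be found.

Now for $\alpha<\delta<\lambda^+$ let
$$R(\alpha,\delta)=\{(i,g_\delta(i)): i\in P(\alpha,\delta)\ \&\ g_\delta(i)<m(\alpha,\delta)\},$$
and define
$$h_\delta(\alpha)=w_{m(\alpha,\delta)}\big(R(\alpha,\delta)\big).$$

**Claim 2.3.** Suppose that $\beta<\lambda^+$ has cofinality $\lambda$, and $D\subseteq[\beta,\lambda^+)$ has order type $\theta$. Then for all large $\alpha<\beta$ the following holds, where $m=m(\alpha,\beta)$. If

$(a)_D$ for every $i\in P(\alpha,\beta)$, either $G_D(i)\le m$, or $g_\delta(i)\ge m$ for all $\delta\in D$, and

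$(b)_D$ for some $i\in\bigcap_{\delta\in D}P(\alpha,\delta)$, the ordinals $g_\delta(i)$, for $\delta\in D$, are pairwise distinct and less than $m$,

then $m\subseteq\{h_\delta(\alpha):\delta\in D\}$.

**Proof of the Claim.** Let $\langle\delta_j:j<\theta\rangle$ enumerate $D$ increasingly. Let $s^*\in\mathcal S$ be given by $s^*_j=g_{\delta_j}\restriction P(\beta,\delta_j)$. This sequence does not depend on $\alpha$. By Observation 1.7, for all large $\alpha<\beta$ we have $m\ge{\rm rk}(s^*)$ and
$$P(\alpha,\delta_j)=P(\beta,\delta_j)\cup P(\alpha,\beta)\quad\text{for all }j<\theta.$$
Fix such an $\alpha$. All ordinals occurring in $s^*$ are below $m$. Hence $m(\alpha,\delta_j)=m$ for every $j$, and
$$R(\alpha,\delta_j)=s^*_j\cup\{(i,g_{\delta_j}(i)):i\in P(\alpha,\beta)\ \&\ g_{\delta_j}(i)<m\}.$$

By $(a)_D$, a position $i\in P(\alpha,\beta)$ satisfies $g_{\delta_j}(i)<m$ exactly when $G_D(i)\le m$, regardless of $j$. So the sequence $s=\langle R(\alpha,\delta_j):j<\theta\rangle$ is the coordinatewise union of $s^*$ and finitely many sequences $s^{D,i}$ of rank $\le m$. Therefore $s\in\mathcal S_m$.

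Each $R(\alpha,\delta_j)$ is a finite function. By $(b)_D$ these functions take pairwise distinct values at a common argument, so $s$ is one-to-one. Since $h_{\delta_j}(\alpha)=w_m(s_j)$, the conclusion follows from $(\ast)$. $\bigstar_{2.3}$

**Claim 2.4.** Suppose that $\beta<\lambda^+$ has cofinality $\lambda$, and $D_0<D_1<\cdots$ are subsets of $[\beta,\lambda^+)$, each of order type $\theta$. Then for all large $\alpha<\beta$ there is $k<\omega$ such that $(a)_{D_k}$ holds.

**Proof of the Claim.** By $(\ast\ast)$, and since only $\theta$ many requirements are involved, there is $\nu<\lambda$ such that
$$i\ge\nu\ \&\ k<l<\omega\ \&\ \delta\in D_l\ \Longrightarrow\ G_{D_k}(i)<g_\delta(i).$$
For all large $\alpha<\beta$, the ordinal $m=m(\alpha,\beta)$ exceeds $G_{D_k}(i)$ for all $i<\nu$ and $k<\omega$. Fix such an $\alpha$.

Suppose that $i\in P(\alpha,\beta)$ is a counterexample to $(a)_{D_k}$. Then $G_{D_k}(i)>m$, so $i\ge\nu$. It follows that $g_\delta(i)>m$ whenever $l>k$ and $\delta\in D_l$. Hence $i$ is not a counterexample to $(a)_{D_l}$ for any $l>k$.

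So each position is a counterexample for at most one $k$. As $P(\alpha,\beta)$ is finite, all but finitely many $k$ are as required. $\bigstar_{2.4}$

**Claim 2.5.** Suppose that $A<B$ are subsets of $\lambda^+$ with ${\rm otp}(A)=\lambda^2$ and $|B|=\theta$. Then there is $\beta<\sup A$ with ${\rm cf}(\beta)=\lambda$ and $\sup(A\cap\beta)=\beta$, such that for all large $\alpha<\beta$, condition $(b)_D$ holds for every $D\subseteq B$ of order type $\theta$.

**Proof of the Claim.** Let $\varepsilon=\sup A$. Then ${\rm cf}(\varepsilon)=\lambda$ and $B\subseteq[\varepsilon,\lambda^+)$. By $(\ast\ast)$ there is $\nu<\lambda$ such that for each $i\ge\nu$ the map $\delta\mapsto g_\delta(i)$ is one-to-one on $B$.

Since $A$ has order type $\lambda^2$, its limit points of cofinality $\lambda$ below $\varepsilon$ are unbounded in $\varepsilon$. Apply Observation 1.7 at $\varepsilon$ to choose one of them, $\beta$, so large that
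$$i^*={\rm otp}(c_\varepsilon\cap\beta)\ge\nu\qquad\text{and}\qquad P(\beta,\varepsilon)\subseteq P(\beta,\delta)\ \text{ for all }\delta\in B.$$
Then $i^*\in P(\beta,\delta)$ for all $\delta\in B$.

Now apply Observation 1.7 at $\beta$. For all large $\alpha<\beta$ and all $\delta\in B$, we have $i^*\in P(\alpha,\delta)$ and $g_\delta(i^*)<m(\alpha,\beta)$. So $i^*$ witnesses $(b)_D$. $\bigstar_{2.5}$

*Continuation of the Proof of Theorem 2.1.*

(i) Cut $B$ into consecutive intervals $D_k$, for $k<\omega$, of order type $\theta$. Let $\beta$ be as in Claim 2.5. Since ${\rm cf}(\beta)$ is uncountable, we can choose $\alpha\in A\cap\beta$ so large that $m(\alpha,\beta)>\xi$, the conclusions of Claims 2.4 and 2.5 hold, and the conclusion of Claim 2.3 holds for every $D_k$. For some $k$ both $(a)_{D_k}$ and $(b)_{D_k}$ hold, so $\xi\subseteq\{h_\delta(\alpha):\delta\in D_k\}$.

(ii) Write $H=A\cup B$, where $A<B$, ${\rm otp}(A)=\lambda^2$ and ${\rm otp}(B)=\theta$. Fix $\xi<\lambda$, and let $\beta$ be as in Claim 2.5. The set $A\setminus\beta$ still has order type $\lambda^2$, so it has subsets $D_0<D_1<\cdots$ of order type $\theta$. By $(\ast\ast)$, choose $\nu<\lambda$ such that for each $i\ge\nu$ the map $\delta\mapsto g_\delta(i)$ is strictly increasing on $B\cup\bigcup_kD_k$.

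Choose $\alpha\in A\cap\beta$ so large that, with $m=m(\alpha,\beta)$:

- $m>\xi$, and $m\ge G_B(i)$ for all $i<\nu$;
- $P(\alpha,\beta)\subseteq P(\alpha,\delta)$ for all $\delta\in\bigcup_kD_k$;
- the conclusion of Claim 2.3 holds for $B$ and for every $D_k$;
- $(b)_B$ holds, and $(a)_{D_k}$ holds for some $k$, which we fix.

*Case 1.* There are $i\in P(\alpha,\beta)\setminus\nu$ and $\delta\in B$ with $g_\delta(i)<m$.

As $D_k<B$, the values $g_\gamma(i)$ for $\gamma\in D_k$ are pairwise distinct and less than $g_\delta(i)$. So $i$ witnesses $(b)_{D_k}$. By Claim 2.3, $h_\gamma(\alpha)=\xi$ for some $\gamma\in D_k$.

*Case 2.* Otherwise.

Then $(a)_B$ holds. Indeed, positions $i<\nu$ satisfy its first alternative, and positions $i\ge\nu$ satisfy the second. By Claim 2.3, $h_\delta(\alpha)=\xi$ for some $\delta\in B$.

In both cases a pair from $H$ receives the value $\xi$. $\bigstar_{2.1}$

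**Corollary 2.6.** If $\lambda=\theta^+=2^\theta$, then $\clubsuit^{\rm bd}(\lambda^+)$ holds.

**Proof.** Take the functions from Theorem 2.1, and replace values $\ge\theta$ by $0$. Suppose that $X$ and $f$ form a counterexample, and let $B$ be a set of exceptional ordinals of order type $\theta\cdot\omega$. Since $|B|<\lambda={\rm cf}(\sup X)$, there is a nonempty final segment $A$ of $X$ on which $f$ differs everywhere from each $h_\delta$ with $\delta\in B$. As ${\rm otp}(A)=\lambda^2$, this contradicts Theorem 2.1(i) for $\xi=\theta$. $\bigstar_{2.6}$

For two colours no assumption on cardinal arithmetic is needed.

**Theorem 2.7.** For every infinite cardinal $\theta$, if $\lambda=\theta^+$ then
$$\lambda^+\not\to(\lambda^2+\theta)^2_2.$$
In particular, $\omega_2\not\to(\omega_1^2+\omega)^2_2$.

**Proof.** If $2^\theta\ge\lambda^+$, then already $\lambda^+\not\to(\lambda)^2_2$ by Fact 1.4(1). Otherwise $2^\theta=\lambda$, and Theorem 2.1 applies. For $\alpha<\delta$ let $d(\alpha,\delta)=\min\{h_\delta(\alpha),1\}$. By clause (ii), $d$ takes both values on every set of order type $\lambda^2+\theta$. $\bigstar_{2.7}$

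## 3. The bound is exact

**Theorem 3.1.** Assume CH and $\omega_2\to(\omega_1^2,\omega_1^2+\omega)^2$. Then for every $n<\omega$,
$$\omega_2\to(\omega_1^2+n,\ \omega_1^2+\omega)^2.$$

**Remark 3.2.** By Fact 1.2, the assumptions are consistent relative to an almost huge cardinal. So at $\omega_2$, neither of the two order types in Theorem 2.7 can be lowered.

**Proof.** Suppose that $d:[\omega_2]^2\to2$ has no $0$-homogeneous set of type $\omega_1^2+n$ and no $1$-homogeneous set of type $\omega_1^2+\omega$. For $\delta<\omega_2$ let
$$N(\delta)=\{\alpha<\delta:d(\alpha,\delta)=0\}.$$

We define *$k$-blocks* by induction on $k$. A block $\mathbf Y$ has a *body* and a *field*. These are bounded subsets of $\omega_2$, the first contained in the second. A block also determines which subsets of $\omega_2$ are *null* for it.

A $0$-block is a $0$-homogeneous set $Y$ of order type $\omega_1^2$. Its body and its field are both $Y$. A set $X$ is null for it if ${\rm otp}(X\cap Y)<\omega_1^2$.

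A $(k+1)$-block is a pair $\mathbf Y=(\langle\mathbf Y_\eta:\eta<\omega_1\rangle,t)$, where the $\mathbf Y_\eta$ are $k$-blocks and $t<\omega_2$. Its body is the union of the bodies of the $\mathbf Y_\eta$, and its field is ${\rm fld}(\mathbf Y)=\{t\}\cup\bigcup_\eta{\rm fld}(\mathbf Y_\eta)$. We require:

$(\alpha)$ ${\rm fld}(\mathbf Y_\eta)<{\rm fld}(\mathbf Y_{\eta'})<\{t\}$ for $\eta<\eta'$.

$(\beta)$ If $\delta\in{\rm fld}(\mathbf Y)$ lies above ${\rm fld}(\mathbf Y_\eta)$, then $N(\delta)$ is null for $\mathbf Y_\eta$.

$(\gamma)$ If $\alpha$ is below the supremum of the body, then for all large $\eta<\omega_1$, every $\delta\in{\rm fld}(\mathbf Y_\eta)$ satisfies $\delta>\alpha$ and $d(\alpha,\delta)=d(\alpha,t)$.

A set is null for $\mathbf Y$ if it is null for $\mathbf Y_\eta$ for all large $\eta<\omega_1$.

**Note 3.3.** Let $\mathbf Y$ be a $k$-block.

(1) The null sets form a proper $\sigma$-ideal on $\omega_2$, and the body contains a $0$-homogeneous set of type $\omega_1^2$.

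[Why? By induction on $k$, starting from Observation 1.5.]

(2) Suppose that $X$ is not null for $\mathbf Y$. Then there is a $k$-block $\mathbf Y'$ such that the body of $\mathbf Y'$ is contained in both $X$ and the body of $\mathbf Y$, we have ${\rm fld}(\mathbf Y')\subseteq{\rm fld}(\mathbf Y)$, and every set null for $\mathbf Y$ is null for $\mathbf Y'$.

[Why? For $k=0$, intersect with $X$. In the inductive step, keep $t$ and the uncountably many $\mathbf Y_\eta$ for which $X$ is not null. Apply the induction hypothesis to each of them, and re-index. Conditions $(\alpha)$ and $(\gamma)$ are inherited. So is $(\beta)$, because null sets stay null.]

Fix a large regular $\chi$. Call $(M,t)$ *suitable* if $M\prec({\mathcal H}(\chi),\in)$ has size $\aleph_1$, is closed under countable sequences and contains $d$, while $t\in\omega_2\setminus M$. By CH, any subset of $\omega_2$ belongs to such an $M$. The set $M\cap\omega_2$ is an ordinal, and it includes every bounded subset of $\omega_2$ which belongs to $M$. So any $X\in M$ with $t\in X\subseteq\omega_2$ is unbounded.

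**Claim 3.4.** If $(M,t)$ is suitable, $X\in M$ and $t\in X\subseteq\omega_2$, then $X\cap M\cap N(t)\neq\emptyset$.

**Proof of the Claim.** Suppose not. Then for each $\gamma\in M\cap\omega_2$, the ordinal $t$ witnesses that
$$(\exists\delta\in X\setminus\gamma)\ [N(\delta)\cap X\cap\gamma=\emptyset].$$
By elementarity this statement holds for every $\gamma<\omega_2$. A recursion of length $\omega_2$ now gives an unbounded $1$-homogeneous subset of $X$, a contradiction. $\bigstar_{3.4}$

**Claim 3.5.** For every $k<\omega$:

$(1)_k$ Every unbounded $Z\subseteq\omega_2$ includes the field of a $k$-block.

$(2)_k$ If $(M,t)$ is suitable, $X\in M$ and $t\in X\subseteq\omega_2$, then there is a $k$-block $\mathbf Y\in M$ with ${\rm fld}(\mathbf Y)\subseteq X$ for which $N(t)$ is null.

**Proof of the Claim.** Statement $(1)_0$ is the assumed partition relation, applied to $Z$.

*$(1)_k$ implies $(2)_k$.* Suppose that $(2)_k$ fails for $M,t,X$. By $(1)_k$ and elementarity there is a $k$-block $\mathbf Y^0\in M$ with field contained in $X$. By induction on $l<n$ we choose $\delta_l\in M\cap N(t)$ and a $k$-block $\mathbf Y^{l+1}\in M$ with field contained in ${\rm fld}(\mathbf Y^l)$.

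At stage $l$, let $X_l$ be the set of $\delta<\omega_2$ above ${\rm fld}(\mathbf Y^0)$ such that $\delta_0,\ldots,\delta_{l-1}\in N(\delta)$ and $N(\delta)$ is not null for $\mathbf Y^l$. Then $X_l\in M$, and $t\in X_l$ by the failure of $(2)_k$. Claim 3.4 gives $\delta_l\in X_l\cap M\cap N(t)$. Obtain $\mathbf Y^{l+1}$ by applying Note 3.3(2), within $M$, to $\mathbf Y^l$ and $N(\delta_l)$.

Now take a $0$-homogeneous set of type $\omega_1^2$ in the body of $\mathbf Y^n$. Together with $\delta_0,\ldots,\delta_{n-1}$ it forms a $0$-homogeneous set of type $\omega_1^2+n$, a contradiction.

*$(2)_k$ implies $(1)_{k+1}$.* Take a suitable $(M,t)$ with $Z\in M$ and $t\in Z$. List $M\cap\omega_2$ as $\{\alpha_\zeta:\zeta<\omega_1\}$. By induction on $\eta<\omega_1$ we choose $k$-blocks $\mathbf Y_\eta\in M$ for which $N(t)$ is null.

Let $Z_\eta$ be the set of $\delta\in Z$ such that for all $\zeta<\eta$:

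- $\delta$ lies above $\alpha_\zeta$ and above ${\rm fld}(\mathbf Y_\zeta)$;
- $d(\alpha_\zeta,\delta)=d(\alpha_\zeta,t)$;
- $N(\delta)$ is null for $\mathbf Y_\zeta$.

We have $t\in Z_\eta$. Also $Z_\eta\in M$, because $M$ is closed under countable sequences. Choose $\mathbf Y_\eta$ by applying $(2)_k$ to $Z_\eta$. Then $(\langle\mathbf Y_\eta:\eta<\omega_1\rangle,t)$ is a $(k+1)$-block with field contained in $Z$. $\bigstar_{3.5}$

**Claim 3.6.** The body of any $2$-block contains a $1$-homogeneous set of order type $\omega_1^2$.

**Proof of the Claim.** Write the block as $\mathbf Y=(\langle\mathbf Y_\eta:\eta<\omega_1\rangle,t)$, with $\mathbf Y_\eta=(\langle Y_{\eta,\zeta}:\zeta<\omega_1\rangle,t_\eta)$. Fix $p:\omega_1\to\omega_1$ taking every value uncountably often.

By induction on $\nu<\omega_1$ we choose $\eta_\nu<\omega_1$ and a point $\alpha_\nu$ in the body of $\mathbf Y_{\eta_\nu}$. Writing $H_\nu=\{\alpha_\mu:\mu<\nu\}$ and $T_\nu=\{t\}\cup\{t_{\eta_\mu}:\mu<\nu\}$, we maintain:

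$(\dagger)_\nu$ If $\alpha\in H_\nu$, $\delta\in H_\nu\cup T_\nu$ and $\alpha<\delta$, then $d(\alpha,\delta)=1$.

If $p(\nu)=p(\mu)$ for some $\mu<\nu$, let $\eta_\nu=\eta_\mu$. Otherwise use $(\gamma)$ for $\mathbf Y$ to choose $\eta_\nu$ above all earlier $\eta_\mu$, with $d(\alpha,t_{\eta_\nu})=d(\alpha,t)=1$ for all $\alpha\in H_\nu$. Put $\eta=\eta_\nu$. In either case, $d(\alpha,t_\eta)=1$ for all $\alpha\in H_\nu\cap t_\eta$.

Let $Q$ be the countable set of elements of $H_\nu\cup T_\nu\cup\{t_\eta\}$ which are $\ge t_\eta$. For each $\delta\in Q$, the set $N(\delta)$ is null for $\mathbf Y_\eta$. This follows from $(\beta)$ for $\mathbf Y_\eta$ if $\delta=t_\eta$, and from $(\beta)$ for $\mathbf Y$ otherwise. Also, each element of $H_\nu\cap t_\eta$ is below the supremum of the body of $\mathbf Y_\eta$, so $(\gamma)$ for $\mathbf Y_\eta$ applies to it. Hence for all large $\zeta$:

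- $\bigcup_{\delta\in Q}N(\delta)$ is null for $Y_{\eta,\zeta}$;
- if $\alpha\in H_\nu\cap t_\eta$ and $\gamma\in Y_{\eta,\zeta}$, then $\alpha<\gamma$ and $d(\alpha,\gamma)=1$.

For one such $\zeta$, choose $\alpha_\nu\in Y_{\eta,\zeta}\setminus\bigcup_{\delta\in Q}N(\delta)$. Every element of $H_\nu\cup T_{\nu+1}$ above $\alpha_\nu$ lies in $Q$, so $(\dagger)_{\nu+1}$ holds.

The set $\{\alpha_\nu:\nu<\omega_1\}$ is $1$-homogeneous. It meets the bodies of uncountably many $\mathbf Y_\eta$ in uncountable sets, so its order type is at least $\omega_1^2$. $\bigstar_{3.6}$

*Continuation of the Proof of Theorem 3.1.* Take a suitable $(M,t)$. By Claim 3.5 there is a $2$-block $\mathbf Y\in M$ for which $N(t)$ is null. The set of all $\delta$ above ${\rm fld}(\mathbf Y)$ with $N(\delta)$ null for $\mathbf Y$ belongs to $M$ and contains $t$, so it is unbounded. By Fact 1.4(2), it has a $1$-homogeneous subset $B$ of order type $\omega$.

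The set $\bigcup_{\delta\in B}N(\delta)$ is null for $\mathbf Y$. By Note 3.3, it is disjoint from the body of some $2$-block whose field is contained in ${\rm fld}(\mathbf Y)$. Claim 3.6 gives a $1$-homogeneous set $A$ of type $\omega_1^2$ in that body. Then $A\cup B$ is $1$-homogeneous of type $\omega_1^2+\omega$, a contradiction. $\bigstar_{3.1}$

Combining Fact 1.2 with Theorems 2.7 and 3.1, we obtain the following.

**Conclusion 3.7.** Suppose that CH holds and there is a normal $\aleph_1$-dense ideal on $\omega_1$. Then
$$\omega_2\to(\alpha)^2_2\quad\text{if and only if}\quad\alpha<\omega_1^2+\omega.$$
So, granting the consistency of an almost huge cardinal, the ZFC bound $\omega_1^2+\omega$ is the best possible.

Finally, we note two limitations on the guessing principle itself.

**Observation 3.8.**

(1) Under the hypothesis of Fact 1.2, $\clubsuit^{\rm bd}(\omega_2)$ becomes false if $\omega_1^2$ is replaced in it by any nonzero limit ordinal $\sigma<\omega_1^2$.

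[Why? Given the functions $h_\delta$, take $H$ of type $\omega_1^2$ on which $\min\{h_\delta(\alpha),1\}$ has a constant value $k$. Let $X$ consist of the first $\sigma$ elements of $H$, and let $f$ be constantly $1-k$ on $X$. For the uncountably many $\delta\in H\setminus X$, the function $h_\delta$ agrees with $f$ nowhere.]

(2) If $\mathfrak p>\aleph_1$, then $\clubsuit^{\rm bd}(\omega_2)$ fails. So the arithmetic assumption cannot be dropped from Corollary 2.6.

[Why? Given the functions $h_\delta$, let $\delta(n,l)=\omega_1^2+\omega\cdot n+l$. Let $e_\alpha(n,l)=\min\{h_{\delta(n,l)}(\alpha),1\}$ for $\alpha<\omega_1^2$. Fix a nonprincipal ultrafilter on $\omega$. Let $k_\alpha(n)$ be the limit of $e_\alpha(n,l)$ along it, and let $k_\alpha$ be the limit of $k_\alpha(n)$.

Take an infinite $Z\subseteq\omega$ almost contained in each of the $\aleph_1$ many sets witnessing these limits. Since $\mathfrak b\ge\mathfrak p>\aleph_1$, there are $g\in{}^\omega\omega$ and numbers $n_\alpha$ such that $e_\alpha(n,l)=k_\alpha$ whenever $n\in Z\setminus n_\alpha$ and $l\in Z\setminus g(n)$.

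By Observation 1.5, the pair $(n_\alpha,k_\alpha)$ has a constant value $(n^*,k)$ on a set $X$ of type $\omega_1^2$. The constant function $1-k$ on $X$ agrees nowhere with $h_{\delta(n,l)}$, for $n\in Z\setminus n^*$ and $l\in Z\setminus g(n)$. These ordinals $\delta(n,l)$ form a set of order type $\omega\cdot\omega$.]
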